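# The existence criterion for discrete series on reductive and real spherical homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G/H$ be an algebraic homogeneous space of a real reductive group, with $H$ reductive. We prove that $L^2(G/H)$ has an irreducible subrepresentation if and only if the annihilator of $\operatorname{Lie}H$ contains a non-empty open set of elliptic elements. We prove the same for all unimodular real spherical spaces. This extends the rank criteria of Harish-Chandra and Oshima–Matsuki. It proves two conjectures of Kobayashi for algebraic pairs, and the conjecture of Krötz, Kuit, Opdam and Schlichtkrull.

## 1. Introduction

The Plancherel theorem of Delorme [De] and van den Ban–Schlichtkrull [BS] decomposes $L^2$ of a reductive symmetric space into representations induced from discrete series. The rank condition and the reality of the infinitesimal characters of discrete series are inputs to it. Beyond symmetric spaces, it has been an open problem to decide when discrete series exist at all.

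Let $\mathbf G$ be a connected reductive group over $\mathbb R$ and $\mathbf H$ a proper algebraic $\mathbb R$-subgroup. Let $G$ be an open subgroup of $\mathbf G(\mathbb R)$ and $H$ an open subgroup of $G\cap\mathbf H$, with Lie algebras $\mathfrak g_0$ and $\mathfrak h_0$. Let $K\subset G$ be a maximal compact subgroup. Put $X=G/H$, and let $\operatorname{Disc}(X)$ be the set of classes of irreducible subrepresentations of $L^2(X)$. The space $X$ is *real spherical* if a minimal parabolic subgroup has an open orbit on it.

**Theorem A.** *Suppose that $\mathbf H$ is reductive, or that $X$ is real spherical and has an invariant measure. The following are equivalent.*

- (a) $\operatorname{Disc}(X)$ *is non-empty.*
- (b) $\operatorname{Disc}(X)$ *is infinite.*
- (c) *The elliptic elements of $\mathfrak h_0^\perp\subset\mathfrak g_0^*$ have non-empty interior in $\mathfrak h_0^\perp$.*

**Theorem B.** *Let $\mathbf H$ be reductive. The infinitesimal character of every $\pi\in\operatorname{Disc}(X)$ lies in $\frac14\mathcal L$, where $\mathcal L$ is the character lattice of a maximal torus of $\mathbf G$. Each $K$-type occurs in only finitely many members of $\operatorname{Disc}(X)$.*

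### Previous results

Theorem A is due to Harish-Chandra [HC] for groups, and to Flensted-Jensen [FJ] and Oshima–Matsuki [OM] for symmetric spaces. The implication (c)⇒(b) was proved by Delorme–Knop–Krötz–Schlichtkrull [DKKS] for real spherical spaces, and by Harris–Oshima [HO, Thm. 1.7] for all unimodular $H$.

Non-existence was known for special families (see [Ko, §3]). Recently Maeda–Oshima [MO] proved $\operatorname{Disc}(G/H)\subset\operatorname{Disc}(G)$ when $H$ is reductive and small in a precise sense. For real spherical spaces, Theorem B, with a different lattice, is the main result of [KKOS1].

### What is new

The new statements are (a)⇒(c), hence (a)⇒(b), and Theorem B without sphericity. For algebraic pairs, Theorem A solves Kobayashi's Problem 3.4 and proves his Conjectures 3.6 and 3.7 in [Ko]. It proves Conjecture 1.1 of [KKOS2] in full. It answers Question 1 of [HO] in the two stated cases. Unimodular subgroups that are neither reductive nor real spherical are not treated.

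### Method

As in the treatment of the group case in [KKOS2], we translate one discrete series far into the generic range. On $G/H$ there are two obstacles: translation might kill the $H$-invariant functional, and it might leave $L^2$. Moreover, multiplicities can be infinite, and the usual asymptotic expansions of eigenfunctions are not available.

Section 3 shows that a suitable translation away from the origin is non-zero. It adapts Vogan's lowest $K$-type argument [Vo]. It rests on an inequality related to those of Benoist–Kobayashi [BK]; the role of instability was suggested by [MN] and [PV].

Section 4 shows that spectral measures of rational test functions have periods as their Laplace transforms. The monodromy theorem then replaces the theory of exponents.

Section 5 shows that the translated parameter is again discrete. It uses multipliers that vanish on unwanted parts of the spectrum, as in [BLZZ]. Sections 6 and 7 complete the proofs.

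## 2. Preliminaries

In §§2–6, $\mathbf H$ is reductive. A discrete series for $G/H$ gives one for $G^0/H^0$ with the same infinitesimal character. So we assume that $G$, $H$ and $\mathbf H$ are connected. Then $X$ is a finite covering of a component of $\mathbf X(\mathbb R)$, where $\mathbf X=\mathbf G/\mathbf H$ is affine.

### 2.1. Notation

Gothic letters without the subscript $0$ denote complex Lie algebras, except in §7. Put $\mathfrak q=\mathfrak g/\mathfrak h$. Choose maximal $\mathbb R$-tori $\mathbf T_H\subset\mathbf T$ of $\mathbf H$ and $\mathbf G$, and positive systems with half sums $\rho_H$ and $\rho$. The Weyl groups are $W_H$ and $W$. The character and cocharacter lattices of $\mathbf T$ are $\mathcal L$ and $\mathcal L^\vee$.

Let $\Theta\subset GL(\mathcal L)$ be the finite group generated by $W$, $-1$ and the Galois involution. Fix a rational $\Theta$-invariant inner product on $\mathfrak t_{\mathbb R}=\mathcal L\otimes\mathbb R$. Extend it bilinearly and use it to identify $\mathfrak t$ with $\mathfrak t^*$. The words *real* and *rational* refer to $\mathcal L$. Weights of $\mathbf T_H$ are regarded as rational elements of $\mathfrak t_H\subset\mathfrak t$.

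Let $Z=\mathbb C[\mathfrak t]^W$ be the centre of $U(\mathfrak g)$, and write $[\Lambda]=W\Lambda$. Let $F(\gamma)$ be the irreducible $\mathbf G$-module with extremal weight $\gamma$.

The dominant $\gamma$ with $F(\gamma)^{\mathbf H}\neq0$ form a monoid $\mathcal M$ that is stable under duality. Let $V$ be its real span and $r=\dim V\ge1$. Let $\mathbf P$ be the standard parabolic subgroup whose Levi subgroup $\mathbf L$ has as roots the roots orthogonal to $V$. Its half sum $\rho_L$ is orthogonal to $V$.

### 2.2. Tensor products

We use two standard results [BG, §§2, 4]. Here $M$ is any $\mathfrak g$-module and $F$ is a finite-dimensional $\mathbf G$-module.

**(K)** Let $Z\otimes Z$ act on $M\otimes F$, the first factor diagonally and the second on $M$. An element acts by zero if it vanishes at $([\Lambda+\nu],[\Lambda])$ for all $\Lambda\in\mathfrak t$ and all weights $\nu$ of $F$.

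**(T)** Let $M\neq0$ have real infinitesimal character $[\Lambda]$, and let $n\ge1$ satisfy $n\Lambda\in\mathcal L$. Then the generalized $[(n+1)\Lambda]$-eigenspace of $M\otimes F(n\Lambda)$ is non-zero.

We also need the following consequence of (K).

**(K′)** If $M$ has infinitesimal character $[\Lambda]$ and $z\in Z$, then $(z-z(\Lambda'))^{|W|}$ kills the generalized $[\Lambda']$-eigenspace of $M\otimes F$.

Indeed, $\prod_\nu(z-z(\Lambda+\nu))=0$, the product being over the distinct weights of $F$. At most $|W|$ of these satisfy $[\Lambda+\nu]=[\Lambda']$. This proves (K′) when $z$ separates the finitely many classes $[\Lambda+\nu]$, and the general case follows by continuity.

### 2.3. A geometric inequality

For real $\beta\in\mathfrak t_H$ and $\mathfrak v=\mathfrak g,\mathfrak h,\mathfrak q$, let $\rho_{\mathfrak v}(\beta)$ be half the sum of the positive eigenvalues of $\beta$ on $\mathfrak v$. The non-zero weights of $\mathfrak q$, with multiplicities, come in pairs $\pm\alpha$. Taking one weight from each pair, put
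$$\Pi=\Big\{\sum c_\alpha\alpha:\ -\tfrac12\le c_\alpha\le\tfrac12\Big\}.$$
This is a symmetric $W_H$-invariant polytope with support function $\rho_{\mathfrak q}$.

**Lemma 2.1.** *A positive multiple of $\rho-\rho_L$ lies in $\mathcal M$. Moreover, for all real $\beta\in\mathfrak t_H$,*
$$\rho_{\mathfrak h}(\beta)-\rho_{\mathfrak q}(\beta)\le|\rho_L|\,|\beta|.\tag{2.1}$$

*Proof.* By the local structure theorem [Kn, §§2–3], an open subset of $\mathbf X$ has the form $\mathbf P\times_{\mathbf L}S$, with $[\mathbf L,\mathbf L]$ acting trivially on $S$. So the generic stabilizer of $\mathbf H$ on $\mathcal P=\mathbf G/\mathbf P$ is reductive.

We claim that $\mathcal P$ has an $\mathbf H$-semistable point for the anticanonical bundle. Suppose not. The open Kempf–Hesselink stratum [Ki, §§12–13] is then $\mathbf H\times_{\mathbf P_\gamma}Y$. Here $\gamma$ is a cocharacter of $\mathbf H$, and $\mathbf P_\gamma\subset\mathbf H$ is its parabolic subgroup, with nilradical $\mathfrak n_\gamma$. The set $Y$ is open in the attracting cell $Y'$ of a component of $\mathcal P^\gamma$. At a fixed point $y_0\in Y$, instability means
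$$\operatorname{tr}(\gamma\mid T_{y_0}\mathcal P)<0.$$

The negative weights on $T_{y_0}\mathcal P$ are those of $\mathfrak h/\mathfrak p_\gamma$. Their sum is $-\operatorname{tr}(\gamma\mid\mathfrak n_\gamma)$.

The stabilizer of a generic point of $Y$ is reductive and lies in $\mathbf P_\gamma$, so it meets the unipotent radical trivially. The wedge product of a basis of $\mathfrak n_\gamma$ is therefore a non-zero polyvector field on $Y'$, of weight $\operatorname{tr}(\gamma\mid\mathfrak n_\gamma)$. Taylor expansion along the fixed component shows that this weight is at most the sum of the positive weights on $T_{y_0}\mathcal P$. Hence $\operatorname{tr}(\gamma\mid T_{y_0}\mathcal P)\ge0$, a contradiction.

Thus $k(\rho-\rho_L)\in\mathcal M$ for all sufficiently divisible $k$. Since $-\rho_L\in W\rho_L$, the module $F(k(\rho-\rho_L))$ occurs in $F(k\rho)\otimes F(k\rho_L)$, by the PRV theorem [Ku]. So $F(k\rho)$ has an $\mathbf H$-type of highest weight $\tau$ with $|\tau|\le k|\rho_L|$.

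The character of $F(k\rho)$ is $\prod_{\alpha>0}(e^{k\alpha/2}+\dots+e^{-k\alpha/2})$. Restrict it to $\mathbf T_H$, separate the factors belonging to $\mathfrak h$ and to $\mathfrak q$, and multiply by the Weyl denominator of $\mathbf H$. This gives
$$\tau+\rho_H\in(k+1)W_H\rho_H+k\Pi.$$
Letting $k\to\infty$, we get $\operatorname{dist}(\rho_H,\Pi)\le|\rho_L|$. This implies (2.1) for dominant $\beta$, and hence for all $\beta$. ∎

Let $\mathcal D$ be the ring of algebraic differential operators on $\mathbf X$. It is a domain, generated by $\mathbb C[\mathbf X]$ and the left action $L$ of $\mathfrak g$. We let $Z$ act on functions by *right* differentiation $R$. Its eigenvalues on $\mathbb C[\mathbf X]$ are $[\gamma+\rho]$ for $\gamma\in\mathcal M$. By Lemma 2.1, the image $Z_X$ of $Z$ in $\mathcal D$ is therefore the coordinate ring of $\Sigma/W$, where
$$\Sigma=W(\rho_L+V_{\mathbb C})=-\Sigma.$$

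## 3. A non-zero outward translation

Let $Q=U(\mathfrak g)/U(\mathfrak g)\mathfrak h$. This is a $(\mathfrak g,\mathbf H)$-module.

**Lemma 3.1.** *Let $\mathcal N\ne0$ be a quotient of $Q$ with real infinitesimal character $[\Lambda_0]$. Let $n\ge1$ satisfy $n\Lambda_0\in\mathcal L$. Put $F_1=F(n\Lambda_0)$, and let $\mathcal N_1\subset\mathcal N\otimes F_1$ be the generalized $[(n+1)\Lambda_0]$-eigenspace.*

*There is a finite-dimensional $\mathbf G$-module $F_2$ with $(\mathcal N_1\otimes F_2)^{\mathbf H}\neq0$, all of whose weights have norm at most $n|\rho_L|+C$. The constant $C$ depends only on $\mathbf G$ and $\mathbf H$.*

*Proof.* By (T), $\mathcal N_1\ne0$. Choose an irreducible $\mathbf H$-submodule $M_\tau\subset\mathcal N_1$ whose highest weight $\tau$ minimizes $\operatorname{dist}(\tau+\rho_H,\Pi)$. Write $\tau+\rho_H=\zeta+\beta$, where $\zeta$ is the nearest point of $\Pi$. We first prove
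$$|\beta|\le(n+1)|\rho_L|.\tag{3.1}$$

Assume $\beta\ne0$. The vector $\beta$ is the unique maximizer of $b\mapsto\langle\tau+\rho_H,b\rangle-\rho_{\mathfrak q}(b)-\frac12|b|^2$, so it is dominant for $\mathbf H$. Also $\langle\zeta,\beta\rangle=\rho_{\mathfrak q}(\beta)$.

Let $\mathfrak m$ be the centralizer of $\beta$ in $\mathfrak g$, and $\mathfrak u$ the sum of its positive eigenspaces. Put $\mathfrak u_H=\mathfrak u\cap\mathfrak h$, $\mathfrak q_+=\mathfrak u/\mathfrak u_H$ and $s=\dim\mathfrak u_H$.

*Step 1: the map $H_s(\mathfrak u_H,M_\tau)\to H_s(\mathfrak u,\mathcal N_1)$ is injective.*

The source is irreducible under $\mathfrak m\cap\mathfrak h$, of highest weight $\tau+2\rho(\mathfrak u_H)$. It suffices to show that this type does not occur in the homology of the quotient complex
$$(\textstyle\bigwedge\mathfrak u\otimes\mathcal N_1)/(\bigwedge\mathfrak u_H\otimes\mathcal N_1).$$
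By the Hochschild–Serre filtration, every type in that homology occurs in some $H_*(\mathfrak u_H,\mathcal N_1)\otimes\bigwedge^j\mathfrak q_+$ with $j\ge1$. If our type occurred, Kostant's homology theorem would give
$$w(\tau'+\rho_H)=\tau+\rho_H-\sigma=\beta+(\zeta-\sigma).$$
Here $\tau'$ is an $\mathbf H$-type of $\mathcal N_1$, $w\in W_H$, and $\sigma$ is a weight of $\bigwedge^j\mathfrak q_+$.

In the expression for $\zeta$, each weight of $\mathfrak q_+$ has coefficient $\frac12$. So $\zeta-\sigma$ lies in $\Pi$, but not on the face where $\langle\cdot,\beta\rangle$ is maximal. Hence $\operatorname{dist}(\tau'+\rho_H,\Pi)<|\beta|$, contrary to the choice of $\tau$.

*Step 2: the eigenvalues of $\beta$ on $H_*(\mathfrak u,Q)$ are at most $2\rho_{\mathfrak h}(\beta)$.*

For the PBW filtration, the associated graded complex is the Koszul complex $\bigwedge\mathfrak u\otimes S(\mathfrak q)$. Its homology is $\bigwedge\mathfrak u_H\otimes S(\mathfrak q/\mathfrak q_+)$, which satisfies the bound.

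*Step 3: comparison.*

Parametrize characters of $Z(\mathfrak m)$ with a shift by $\rho(\mathfrak u)$. Thus $\beta$ has value $\langle\Lambda,\beta\rangle+\rho_{\mathfrak g}(\beta)$ at the parameter $\Lambda$. By the Casselman–Osborne theorem, $Z$ acts on the $\mathfrak u$-homology of any module through $\mathfrak t/W_{\mathfrak m}\to\mathfrak t/W$.

The module $M_\tau$ lifts to $Q\otimes F_1$, because $\mathbf H$ is reductive. By Step 1, the image of
$$H_s(\mathfrak u,Q\otimes F_1)\longrightarrow H_s(\mathfrak u,\mathcal N_1)$$
contains a non-zero vector of $\beta$-eigenvalue
$$\langle\tau,\beta\rangle+2\rho_{\mathfrak h}(\beta)=|\beta|^2+\rho_{\mathfrak g}(\beta).$$
Let $Z(\mathfrak m)\otimes Z$ act on this image, with $Z$ acting through $Q$. The image has an eigenvector with character $(\Lambda^\sharp,[\Lambda_0])$, where $\Lambda^\sharp\in[(n+1)\Lambda_0]$ and $\langle\Lambda^\sharp,\beta\rangle=|\beta|^2$.

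Filter $F_1$ by $(\mathfrak m+\mathfrak u)$-submodules so that $\mathfrak u$ acts trivially on the graded pieces $F'$. Each $\beta$-eigenspace of $H_s(\mathfrak u,Q\otimes F_1)$ then has a finite filtration by subquotients of modules $M\otimes F'$, where $M$ is a $\beta$-eigenspace of $H_s(\mathfrak u,Q)$.

Apply (K) for $\mathfrak m$ to these modules, and use Step 2 and (2.1). We obtain $\Lambda^\sharp=\Lambda^\flat+\nu$, where $\nu$ is a weight of $F_1$, $\Lambda^\flat\in[\Lambda_0]$, and
$$\langle\Lambda^\flat,\beta\rangle\le2\rho_{\mathfrak h}(\beta)-\rho_{\mathfrak g}(\beta)\le|\rho_L|\,|\beta|.$$
Since $|\nu|\le n|\Lambda_0|$, equality in the triangle inequality forces $\Lambda^\sharp=(n+1)\Lambda^\flat$. This proves (3.1). In particular, $|\tau|\le n|\rho_L|+O(1)$.

*Step 4: the module $F_2$.*

Choose $m\ge1$ such that $m$ times every character of $\mathbf T_H$ lies in $\mathcal L$. Write the highest weight of $M_\tau^*$ as $m\tau_1+\tau_2$, with $\tau_1,\tau_2$ dominant and $\tau_2$ in a fixed finite set. The vector of weight $m\tau_1$ in $F(m\tau_1)$ is a highest weight vector for $\mathbf H$. Let $F_2$ be the tensor product of $F(m\tau_1)$ with a fixed $\mathbf G$-module containing all the types $\tau_2$. Then $F_2$ contains $M_\tau^*$ and satisfies the required bound. ∎

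Let $Z\otimes Z$ act on $\mathcal D$ by $(z'\otimes z)D=z'Dz$. The *support* of an element of a module is the zero set of its annihilator. For $\nu\in V$, put
$$C_\nu=\{([\lambda+\nu+\rho_L],[\lambda+\rho_L]):\ \lambda\in V_{\mathbb C}\}.$$

**Proposition 3.2.** *Let $0\ne f\in C^\infty(X)$ be a $Z$-eigenfunction with rational eigenvalue $[\Lambda_0]$. Let $\eta>0$, and let $\mathcal V$ be a finite family of rational subspaces of $\mathfrak t_{\mathbb R}$ of dimension less than $r$.*

*There are $c,C>0$ with the following property. For every large $n$ with $n\Lambda_0\in\mathcal L$, there exist $D\in\mathcal D$ and $\Lambda_n\in\Lambda_0+\mathcal L$ such that:*

1. *$Df$ is a non-zero eigenfunction with eigenvalue $[\Lambda_n]$.*
2. *$|\Lambda_n|\le Cn$, and $W\Lambda_n$ has distance at least $cn$ from every member of $\mathcal V$.*
3. *The support of $D$ lies in a finite union of sets $C_\nu$. For each of these $\nu$,*
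$$[\lambda+\rho_L]=[\Lambda_0]\ \text{ and }\ [\lambda+\nu+\rho_L]=[\Lambda_n]\quad\Longrightarrow\quad|\nu-n\lambda|\le\eta n.$$

*Proof.* Apply Lemma 3.1 to $\mathcal N=R(U(\mathfrak g))f\subset C^\infty(G)$.

For a finite-dimensional module $F$, the map $u\otimes v\mapsto(g\mapsto u(g)\,gv)$ embeds $\mathcal N\otimes F$ equivariantly in $C^\infty(G,F)$. Thus $\mathbf H$-invariants become $F$-valued functions on $X$. Likewise, an element $a=\sum u_i\otimes v_i\in(Q\otimes F)^{\mathbf H}$ defines an $F$-valued differential operator on $X$:
$$D_a\phi(g)=\sum(R(u_i)\phi)(g)\,gv_i.$$
The map $a\mapsto D_a\in\mathcal D\otimes F$ is injective. The diagonal action of $Z$ becomes left multiplication, and its action on $Q$ becomes right multiplication.

*Step 1: a generic eigenvalue.*

For each $V'\in\mathcal V$, choose a linear form $\alpha$ that vanishes on $V'$, vanishes identically on no $wV$, and is integer-valued on $W\Lambda_0+\mathcal L$. This is possible because $\dim V'<r$. Let $J=\lfloor\delta n\rfloor$, with $\delta>0$ to be chosen, and set
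$$z(\Lambda)=\prod_\alpha\ \prod_{w\in W}\ \prod_{j=-J}^{J}(\alpha(w\Lambda)-j).$$
Then $z^{|W|}$ is a non-zero invariant element of $\mathcal D$. Its order $k$ is $O(1+J)$.

Choose a finite-dimensional module $F_3$ and $v\in F_3^{\mathbf H}$ such that the coordinates of $g\mapsto gv$ include $1$ and generate $\mathbb C[\mathbf X]$. Take $0\ne y_0\in(\mathcal N_1\otimes F_2)^{\mathbf H}$. At a point of $X$ where $y_0\ne0$, the components of $y_0\otimes v^{\otimes k}$ span all $k$-jets. Hence $z^{|W|}(y_0\otimes v^{\otimes k})\ne0$.

Put $F'=F_2\otimes F_3^{\otimes k}$. By (K′), there is an eigenvector $y\in(\mathcal N_1\otimes F')^{\mathbf H}$ whose eigenvalue $[\Lambda_n]$ satisfies $z(\Lambda_n)\neq0$. We may take $y$ to be an eigenvector for the action of $Z$ on $\mathcal N_1$ as well. By (K), we may take $\Lambda_n\in\Lambda_0+\mathcal L$, with $|\Lambda_n|=O(n)$. Since $|\alpha(w\Lambda_n)|>J$ for all $\alpha$ and $w$, property 2 holds.

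*Step 2: the support.*

Lift $y$ to $a\in(Q\otimes F_1\otimes F')^{\mathbf H}$. Three copies of $Z$ act on this space: diagonally, through $Q\otimes F_1$, and through $Q$. By (K), the support of $a$ consists of triples
$$\big([\lambda+\rho_L+\nu_1+\nu_2],\ [\lambda+\rho_L+\nu_1],\ [\lambda+\rho_L]\big).\tag{3.2}$$
Here $\nu_1$ and $\nu_2$ are weights of $F_1$ and $F'$, $\lambda\in V_{\mathbb C}$, and the first entry lies in $\Sigma/W$.

As $\mathcal D$ is a domain, $Z^{\otimes3}a$ is torsion-free over the last copy of $Z_X$. So every component of the support has dimension $r$. Each component therefore has the form (3.2), with $\nu_1,\nu_2$ fixed, $\lambda$ running through all of $V_{\mathbb C}$, and
$$\rho_L+\nu_1+\nu_2+V=w(\rho_L+V)$$
for some $w\in W$.

Then $wV=V$, so $w\rho_L\in W_L\rho_L$. The group $W_L$ fixes $V$ pointwise. Let $\nu$ be the projection of $\nu_1+\nu_2$ on $V$. It follows that the first entry of (3.2) is $[\lambda+\nu+\rho_L]$, and that $|\nu-\nu_1-\nu_2|\le2|\rho_L|$.

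Choose an element of $Z^{\otimes3}$ that equals $1$ at $([\Lambda_n],[(n+1)\Lambda_0],[\Lambda_0])$ and vanishes on the components missing this point. Multiply $a$ by a high power of it. This does not change $y$. The support now lies in the union of the components through the point.

On such a component, let $\lambda$ correspond to the point. The triangle inequality gives $\nu_1=n(\lambda+\rho_L)$. Since $V\perp\rho_L$,
$$|\nu-n\lambda|^2+n^2|\rho_L|^2=|\nu-\nu_1|^2\le\big(n|\rho_L|+O(1+J)\big)^2.$$
For small $\delta$ and large $n$, this gives $|\nu-n\lambda|\le\eta n$.

Any other $\lambda$ as in property 3 has the same values of $|\lambda|$ and $|\lambda+\nu|$, hence the same value of $|\nu-n\lambda|$. Finally, take for $D$ a component of $D_a$ with $Df\neq0$. ∎

## 4. Spectral measures and periods

### 4.1. Spectral conventions

The direct integral decomposition of $L^2(X)$ gives a projection-valued measure $\mathsf P$ on $\mathfrak t/W$ for the action of $Z$. We call its atoms *discrete eigenvalues*. Complex conjugation of functions shows that they are stable under $-1$. Only finitely many irreducible unitary representations have a given infinitesimal character. So the discrete eigenvalues are exactly the infinitesimal characters of the members of $\operatorname{Disc}(X)$.

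For a function $m$ on $\mathfrak t$, let $m^\natural$ be its $W$-average, and put $\operatorname{Op}(m)=\int m^\natural\,d\mathsf P$. For the bilinear pairing $(f,\phi)=\int_Xf\phi$, the transpose is $\operatorname{Op}(m)^t=\operatorname{Op}(m(-\,\cdot))$. Let $\omega_\phi$ be the $W$-invariant lift to $\mathfrak t$ of the measure $\|\mathsf P(\cdot)\phi\|^2$.

We use the following standard facts.

- The measure $\omega_\phi$ is carried by the $\Lambda\in\Sigma$ with $\bar\Lambda=\theta\Lambda$ for some $\theta\in\Theta$. This is the Hermitian symmetry of unitary representations.
- If $\phi$ is $K$-finite, then $\operatorname{Re}\Lambda$ is bounded on the support of $\omega_\phi$. This follows from the Langlands classification and the boundedness of unitary matrix coefficients.
- On a fixed finite set of $K$-types, Nelson's Laplacian differs from the Casimir operator by a bounded operator. So the $U(\mathfrak g)$-Sobolev norms are equivalent to the norms $(\int(1+|\Lambda|)^{2k}d\omega_\phi)^{1/2}$. A $K$-finite $\phi$ is an analytic vector exactly when $\int e^{c|\Lambda|}d\omega_\phi<\infty$ for some $c>0$.

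Fix generators $q_i$ of $\mathbb C[\mathbf X]$, and put $|x|^2=1+\sum|q_i(x)|^2$.

### 4.2. Test functions

Realize $G$ as a self-adjoint matrix group, with $K$ its orthogonal part. Put
$$\|g\|^2=\operatorname{tr}(g^Tg)+\operatorname{tr}((g^Tg)^{-1}).$$
This is a regular function on $\mathbf G$. Choose $N_0$ so that $\|g\|^{-N_0/2}$ is integrable over $G$ and over $H$.

The function $\int_H\|gh\|^{-N_0}dh$ is integrable on $X$. It is also bounded, because a representative $g$ of minimal norm in $gH$ satisfies $\|gh\|^2\ge\|h\|$. So it lies in $L^2(X)$.

A *test function* is a function
$$\phi(gH)=\int_H\psi(gh)\,dh,\qquad\psi(g)=q(g)\|g\|^{-2m},\quad q\in\mathbb C[\mathbf G],$$
where the integer $m$ is so large that all left translates of $q$ are $O(\|g\|^{2m-N_0})$ on $G$.

For $a$ in a small complex neighbourhood of the identity, $|\psi(ag)|\le C\|g\|^{-N_0}$ uniformly. Hence $\phi$ is a $K$-finite analytic vector in $L^2(X)$.

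By the Stone–Weierstrass theorem, the functions $\psi$ are dense in $C_0(G)$. So test functions are dense in $L^2(X)$. More generally, suppose that $0\neq u\in|x|^ML^2(X)$ and that $\mathcal C\subset\mathbb C[\mathbf X]$ is finite-dimensional. Apply the same density to the finite measure $u(g)\|g\|^{-2m_0}dg$ with $m_0$ large. We get a test function $\chi$ such that $(u,\chi)\ne0$ and $\mathcal C\chi$ consists of test functions.

### 4.3. Nilsson functions

Let $\mathbf B$ be a smooth irreducible variety. Call a holomorphic germ on $\mathbf B$ *Nilsson* if its derivatives span a finite-dimensional space over $\mathbb C(\mathbf B)$, and the resulting connection has regular singularities and quasi-unipotent local monodromy.

This condition depends only on the differential equations satisfied by the germ. For an analytic function on a connected manifold étale over $\mathbf B(\mathbb R)$, it can therefore be checked near any one point. We use four classical properties, for which see [Dl, Chs. II–III].

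**(N1)** The class is stable under sums, derivatives, multiplication by algebraic functions, and pull-back under finite coverings.

**(N2)** An absolutely convergent integral of a rational form over the oriented fibres of a semialgebraic family is, generically, a Nilsson function of the parameters.

Resolution of singularities turns such an integral into a period of a family of pairs (see [BB]). So (N2) is the regularity and monodromy theorem for the Gauss–Manin connection.

**(N3)** On a normal crossing compactification of its non-singular locus, a Nilsson function is locally a finite sum of terms $y^\alpha(\log y)^kh(y)$. Here $h$ is holomorphic, $\alpha$ has entries in $\frac1N\mathbb Z$, and $N$ depends only on the connection. In particular, its expansions along algebraic curves not contained in the singular locus have exponents in $\frac1N\mathbb Z$.

**(N4)** If $\Phi(s,b)$ is Nilsson on $\mathbb G_m\times\mathbf B$, then near a generic $b$ it has a convergent expansion $\sum s^\xi(\log s)^k\Phi_{\xi,k}(b)$ at $s=0$. The exponents are rational and the coefficients are Nilsson.

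Indeed, the coefficients are solutions of the connections induced on finite-order neighbourhoods of $s=0$ in Deligne's extension.

**Lemma 4.1.** *Let $\phi$ be a test function and $p$ a polynomial on $\mathfrak t$. For $Y\in\mathfrak t_{\mathbb R}$ and $x\in X$, the functions*
$$\Phi_p(Y,x)=\big(\operatorname{Op}(pe^{\langle\cdot,Y\rangle})\phi\big)(x),\qquad\Omega_p(Y)=\int p(\Lambda)e^{\langle\Lambda,Y\rangle}d\omega_\phi(\Lambda)$$
*are real analytic. They are Nilsson functions of $(e^Y,x)$ and of $e^Y\in\mathbf T$, respectively.*

*Proof.* Analyticity follows from §4.1 and the Sobolev lemma. Since $p$ can be produced by differentiating in $Y$, it suffices to treat $p=1$ and small $Y$.

Let $U$ be a compact real form of $\mathbf G(\mathbb C)$. The elements $\int_U(\operatorname{Ad}(u)Y)^kdu$ of $U(\mathfrak g)$ lie in $Z$. Taylor expansion and Weyl's character formula give
$$\int_U\!\int_H\psi(ue^Yu^{-1}gh)\,dh\,du=(\operatorname{Op}(J_Y)\phi)(gH),$$
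where
$$J_Y(\Lambda)=\frac{\varpi(\rho)}{\varpi(\Lambda)}\,\frac{\sum_w\det(w)e^{\langle w\Lambda,Y\rangle}}{\Delta(Y)}.$$
Here $\varpi$ is the product of the positive roots and $\Delta$ is the Weyl denominator. To verify the formula for $J_Y$, note that its Taylor coefficients in $Y$ are polynomials in $\Lambda$, so they can be computed on finite-dimensional modules.

The integral is Nilsson by (N2). So is its inner product with $\phi$, which is an integral of a rational form over $U\times H\times G$. Multiplying by $\Delta(Y)$ and then applying $\varpi(\partial_Y)$ gives non-zero constant multiples of $\Phi_1$ and $\Omega_1$. ∎

### 4.4. The shape of the spectrum

Let $\mathcal E$ be the finite family of subspaces $wV\cap\ker(1+\theta)$, for $w\in W$ and $\theta\in\Theta$. A *piece* is a set $A+iE$, where
$$E=wV\cap\ker(1+\theta),\qquad A\in w(\rho_L+V),\qquad A\perp E.$$
Its *span* is $A+E_{\mathbb C}$. If the span contains a point $\Lambda_*$, then on the piece
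$$\operatorname{Re}(\Lambda-\Lambda_*)=-\operatorname{pr}_E\operatorname{Re}\Lambda_*.\tag{4.1}$$

**Proposition 4.2.** *The spectral measure of a test function is carried by finitely many pieces.*

*Proof.* Write $\omega=\omega_\phi$, and let $N$ be given by (N3) for $\Omega_1$. The same $N$ works for every $\Omega_p$.

Choose a $\Theta$-stable rational lattice $\Gamma\subset\mathfrak t_{\mathbb R}$ with the following property. If $F_0$ is the fixed space of a subgroup of $\Theta$, and $A\in F_0$ satisfies $\langle A,F_0\cap\mathcal L^\vee\rangle\subset\frac1N\mathbb Z$, then $A\in\Gamma$.

The real parts in the support of $\omega$ are bounded, say by $R$. By §4.1 it suffices to prove that $\operatorname{Re}\Lambda\in\Gamma$ almost everywhere.

Suppose not. Restrict $\omega$ to $\{\operatorname{Re}\Lambda\notin\Gamma\}$ and push it forward by $\operatorname{Re}$, obtaining a measure $\omega'\neq0$. Let $A_0$ be a point of maximal norm in its support. Then $A_0\ne0$. Put
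$$p(\Lambda)=\prod_{A\in\Gamma,\ |A_0|<|A|\le R}\langle\Lambda-A,A\rangle^2.$$
This is the square of a real $\Theta$-invariant polynomial, so $p\ge0$ on the support of $\omega$. It has no zero with $|\operatorname{Re}\Lambda|\le|A_0|$. It vanishes almost everywhere outside that region, since $\operatorname{Re}\Lambda\perp\operatorname{Im}\Lambda$.

Let $F_0$ be the fixed space of the stabilizer $\Theta_{A_0}$. If $\operatorname{Re}\Lambda$ is near $A_0$ and $\bar\Lambda=\theta\Lambda$, then $\theta\in\Theta_{A_0}$. Hence $\operatorname{Im}\Lambda\perp F_0$.

Take $Y\in F_0\cap\mathcal L^\vee$ with direction close to that of $A_0$, and take $c$ slightly smaller than $\langle A_0,Y\rangle$. The cap
$$\{A:\ |A|\le|A_0|,\ \langle A,Y\rangle>c\}$$
is then close to $A_0$. So $\langle\Lambda,Y\rangle$ is real whenever $\Lambda$ lies in the support of $\omega$ and has real part in the cap.

For generic real $Y_0$, let $m$ be the image of $pe^{\langle\cdot,Y_0\rangle}\omega$ under $\langle\cdot,Y\rangle$. It is carried by $\{\operatorname{Re}\xi\le c\}\cup(c,\infty)$. For large $\operatorname{Re}s$,
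$$\int\frac{dm(\xi)}{s-\xi}=\int_0^\infty e^{-st}\,\Omega_p(Y_0+tY)\,dt.$$
By (N3), the right side continues meromorphically, with poles in $\frac1N\mathbb Z$. By Stieltjes inversion, $m$ vanishes on $(c,\infty)\setminus\frac1N\mathbb Z$. Let $Y_0\to0$ and use the positivity of $p$. We obtain
$$\langle A,Y\rangle\in\tfrac1N\mathbb Z\quad\text{for }\omega'\text{-almost every }A\text{ near }A_0.\tag{4.2}$$

In particular, $\langle A_0,Y\rangle\in\frac1N\mathbb Z$. The permitted $Y$ generate $F_0\cap\mathcal L^\vee$, so $A_0\in\Gamma$.

We may now take $Y$ proportional to $A_0$. Then (4.2) gives $\langle A,A_0\rangle=|A_0|^2$ almost everywhere near $A_0$. Since $|A|\le|A_0|$, this forces $A=A_0\in\Gamma$. That contradicts the definition of $\omega'$. ∎

**Proposition 4.3.** *Every discrete eigenvalue $[\Lambda_0]$ is rational. It has an eigenfunction $f\ne0$ which is a smooth vector in $L^2(X)$ and satisfies $|x|^\varepsilon f\in L^2(X)$ for some $\varepsilon>0$.*

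*Proof.* Choose a test function $\phi$ with $f=\mathsf P([\Lambda_0])\phi\neq0$. Take finitely many pieces carrying $\omega_\phi$. Choose a polynomial $p$ with $p(\Lambda_0)=1$ that vanishes on those pieces whose span misses $\Lambda_0$.

The cone of real $Y$ satisfying $\langle\operatorname{pr}_E\operatorname{Re}\Lambda_0,Y\rangle\ge0$ for all $E\in\mathcal E$ contains a neighbourhood of $\operatorname{Re}\Lambda_0$. Choose in it a basis $Y_1,\dots,Y_l$ of $\mathfrak t_{\mathbb R}$ consisting of cocharacters. By (4.1),
$$\operatorname{Re}\langle\Lambda-\Lambda_0,Y_j\rangle\le0$$
almost everywhere where $p\neq0$.

Start with the Nilsson function $\Phi_p(\sum t_jY_j,x)$. For $j=1,\dots,l$ in turn, multiply by $e^{-t_j\langle\Lambda_0,Y_j\rangle}$ and take the Cesàro limit as $t_j\to+\infty$.

At each stage the function is bounded for $t_j\ge0$. By dominated convergence, the limit cuts the multiplier down to the hyperplane $\langle\Lambda-\Lambda_0,Y_j\rangle=0$. The limit is analytic in the remaining variables, by §4.1. The final limit is a positive multiple of $f$.

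Apply (N4) with $s=e^{-t_j}$. Boundedness excludes all growing terms. So the Cesàro limit is the coefficient of $s^{-\langle\Lambda_0,Y_j\rangle}$, and it is again Nilsson. None of the limits is zero, so every $\langle\Lambda_0,Y_j\rangle$ is rational. Thus $\Lambda_0$ is rational and $f$ is Nilsson.

Take a real normal crossing compactification as in (N3). Up to a null set, $X$ is covered by finitely many lifts of small coordinate orthants. On each of these, the invariant measure is comparable to $\prod y_i^{m_i}dy$, and $|x|\le C\prod y_i^{-M}$.

Let $\alpha_i$ be the least exponent of $y_i$ in the expansion of $f$. Square integrability near a generic point of the face $y_i=0$ gives $2\alpha_i+m_i>-1$. On the whole orthant, $|f|$ is bounded by $\prod y_i^{\alpha_i}$ times powers of logarithms. These finitely many strict inequalities imply $|x|^\varepsilon f\in L^2$ for small $\varepsilon>0$. ∎

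## 5. The translated eigenvalues are discrete

From now on, $\mathcal V$ consists of the subspaces of dimension less than $r$ among
$$0,\qquad V\cap wV,\qquad V\cap\ker(1-\theta),\qquad wV\cap E^\perp,$$
where $w\in W$, $\theta\in\Theta$ and $E\in\mathcal E$.

**Proposition 5.1.** *Let $[\Lambda_0]$ be a discrete eigenvalue. There are $c,C>0$ and, for infinitely many $n$, discrete eigenvalues $[\Lambda_n]$ with*
$$\Lambda_n\in\Lambda_0+\mathcal L,\qquad|\Lambda_n|\le Cn,\qquad\operatorname{dist}\big(W\Lambda_n,\textstyle\bigcup\mathcal V\big)\ge cn.$$

*Proof.* Take $f$ and $\varepsilon$ from Proposition 4.3. Choose $\eta>0$ smaller than every non-zero number $|\operatorname{pr}_E\Lambda_0|$ with $E\in\mathcal E$. Take $D$ and $\Lambda_n$ from Proposition 3.2, with $n$ so large that
$$cn>|\rho_L|+|\Lambda_0|.$$

Suppose that $[\Lambda_n]$ is not a discrete eigenvalue. We construct functions $u_t$ that escape to infinity on $X$, but whose pairing with $f$ is a non-zero constant.

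*Step 1: set-up.*

Choose a finite-dimensional $G$-stable subspace $\mathcal C\subset\mathbb C[\mathbf X]$ containing $1$, with $D\in\mathcal C\,L(U(\mathfrak g))$. This space of operators also contains $ZDZ$ and is stable under transposition. Choose $M\ge\varepsilon$ such that the elements of $\mathcal C$ are $O(|x|^M)$.

By §4.2, there is $\chi$ such that $(Df,\chi)\ne0$ and $\mathcal C\chi$ consists of test functions. Fix a finite collection of pieces, stable under $W$ and $-1$, that carries the spectral measures of $\mathcal C\chi$. It also carries those of $L(U(\mathfrak g))\mathcal C\chi$. By our supposition, we may omit the one-point piece $\{\Lambda_n\}$ and its conjugates.

For a polynomial $b(\Lambda',\Lambda)$ on $\mathfrak t\times\mathfrak t$, let $b^\natural\in Z\otimes Z$ be its $W\times W$-average. Put
$$u[b]=(b^\natural D)^t\chi\ \in\ L(U(\mathfrak g))\mathcal C\chi.$$
Then
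$$u[p'(\Lambda')p''(\Lambda)]=\operatorname{Op}(p'')^tD^t\operatorname{Op}(p')^t\chi,\tag{5.1}$$
$$(f,u[b])=b^\natural(\Lambda_n,\Lambda_0)\,(Df,\chi).\tag{5.2}$$
The integration by parts in (5.2) is valid because $f$ and the elements of $\mathcal C\chi$ are smooth vectors.

The preimage in $\mathfrak t\times\mathfrak t$ of the sets $C_\nu$ from Proposition 3.2 is a finite union of affine subspaces
$$\{(w'(\lambda+\nu+\rho_L),\ w(\lambda+\rho_L)):\ \lambda\in V_{\mathbb C}\}.$$
Call them *branches*, and let $I$ be the ideal of their union. By the Nullstellensatz, some power $I^k$ lies in the ideal generated by the annihilator of $D$. Hence $u[b]=0$ for $b\in I^k$.

*Step 2: two linearizations.*

Let
$$\ell(\Lambda',\Lambda)=\tfrac12\big(\langle\Lambda',\Lambda'\rangle-\langle\Lambda,\Lambda\rangle-|\Lambda_n|^2+|\Lambda_0|^2\big).$$
Suppose that the $i$-th branch passes through $(\Lambda_n,\Lambda_0)$, at $\lambda=\lambda_0$. On this branch, $\ell=\langle\lambda-\lambda_0,\nu\rangle$. So $\ell$ agrees there with each of the affine functions
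$$\ell_i(\Lambda)=\langle\Lambda-\Lambda_0,\ w(\nu+n\rho_L)\rangle,\qquad\ell_i'(\Lambda')=\langle\Lambda'-\Lambda_n,\ w'\nu\rangle.$$

By Proposition 3.2, $|w(\nu+n\rho_L)-n\Lambda_0|\le\eta n$. On a piece $A+iE$ whose span contains $\Lambda_0$, formula (4.1) gives
$$\operatorname{Re}\ell_i\le-n|\operatorname{pr}_E\Lambda_0|^2+\eta n|\operatorname{pr}_E\Lambda_0|\le0.\tag{5.3}$$

Also $|w'\nu-\Lambda_n|=|\Lambda_0|$. Consider one of our pieces whose span contains $\Lambda_n$. Then $0\ne E\subset w_1V$ and $\Lambda_n\in w_1(\rho_L+V)$ for some $w_1\in W$. Since $w_1V\cap E^\perp\in\mathcal V$, we have $|\operatorname{pr}_E\Lambda_n|\ge cn-|\rho_L|>|\Lambda_0|$. So there is $\kappa>0$ such that, on all these pieces,
$$\operatorname{Re}\ell_i'\le-|\operatorname{pr}_E\Lambda_n|^2+|\Lambda_0|\,|\operatorname{pr}_E\Lambda_n|\le-2\kappa.\tag{5.4}$$

*Step 3: the functions $u_t$.*

Choose polynomials $p_0(\Lambda',\Lambda)$, $p_1(\Lambda')$ and $p_2(\Lambda)$, each equal to $1$ at $(\Lambda_n,\Lambda_0)$, as follows:

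- $p_0$ vanishes on the branches missing $(\Lambda_n,\Lambda_0)$ and at the other points of $W\Lambda_n\times W\Lambda_0$;
- $p_1$ vanishes on the pieces whose span misses $\Lambda_n$;
- $p_2$ vanishes on the pieces whose span misses $\Lambda_0$.

Put $p=p_0^kp_1p_2$. List the branches through $(\Lambda_n,\Lambda_0)$, each $k$ times, with indices $1,\dots,d$. Then
$$p\prod_{i=1}^d(\ell-\ell_i)\in I^k,\qquad p\prod_{i=1}^d(\ell-\ell_i')\in I^k.$$

Define, at first as a formal series,
$$u_t=\sum_{m\ge0}\frac{t^m}{m!}\,u[p\ell^m].$$
Let $e_{j,t}(\Lambda)$ be the divided difference of $\xi\mapsto e^{t\xi}$ at $\ell_1(\Lambda),\dots,\ell_j(\Lambda)$. Define $e'_{j,t}(\Lambda')$ in the same way from the $\ell_i'$. Newton's interpolation formula gives, coefficientwise in $t$,
$$pe^{t\ell}\equiv p\sum_{j=1}^de_{j,t}\prod_{i<j}(\ell-\ell_i)\equiv p\sum_{j=1}^de'_{j,t}\prod_{i<j}(\ell-\ell_i')\pmod{I^k}.$$

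By (5.1), $u_t$ is therefore a finite sum of terms
$$\operatorname{Op}(p''e_{j,t})^t\,D^t\operatorname{Op}(p')^t\chi,\qquad p_2\mid p''.\tag{5.5}$$
It is also a finite sum of terms
$$\operatorname{Op}(p'')^tD^t\,\operatorname{Op}(p'e'_{j,t})^t\chi,\qquad p_1\mid p'.\tag{5.6}$$
The polynomials $p'$ and $p''$ do not depend on $t$.

The spectral measures involved have bounded real parts and an exponential moment. So (5.5) is real analytic on $\mathbb R$ with values in $L^2$, and (5.6) is real analytic with values in $|x|^ML^2$. The two sums have the same Taylor series at $0$. They therefore define the same function $u_t$ for all real $t$. By (5.2) and the choice of $p_0$,
$$(f,u_t)\ \text{ is a non-zero constant.}\tag{5.7}$$

*Step 4: the contradiction.*

For $t\ge0$, the integral formula for divided differences gives
$$|e_{j,t}|\le t^{j-1}\exp(t\max_i\operatorname{Re}\ell_i),$$
and likewise for $e'_{j,t}$. Use (5.3) in (5.5). Use (5.4) and the Sobolev norms of §4.1 in (5.6). We obtain
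$$\|u_t\|_2\le C(1+t)^d,\qquad\big\||x|^{-M}u_t\big\|_2\le Ce^{-\kappa t}.$$
By Hölder's inequality,
$$|(f,u_t)|\le\big\||x|^\varepsilon f\big\|_2\ \|u_t\|_2^{\,1-\varepsilon/M}\ \big\||x|^{-M}u_t\big\|_2^{\,\varepsilon/M}\longrightarrow0.$$
This contradicts (5.7). ∎

## 6. Proof of the theorems for reductive $\mathbf H$

Knop [Kn, §3] proved that
$$\overline{\mathbf G\cdot\mathfrak h^\perp}=\overline{\mathbf G\cdot V_{\mathbb C}}.\tag{6.1}$$
Thus $V_{\mathbb C}$ and $\mathfrak l$ are the objects called $\mathfrak a_X^*$ and $\mathfrak l_X$ in [HO]. We use two results of that paper, Theorems 1.5(ii) and 1.3.

**(HO1)** There is a constant $d_0$ with the following property. Let $\pi\in\operatorname{supp}L^2(X)$. Suppose that every representative $\Lambda\in\rho_L+V_{\mathbb C}$ of its infinitesimal character satisfies $|\langle\Lambda,\alpha^\vee\rangle|\ge d_0$ for all roots $\alpha$ outside $\mathfrak l$. Then $\pi$ is the quantization, in the good range, of a semisimple element $\xi\in i\mathfrak g_0^*$ whose complex centralizer is conjugate to $\mathfrak l$. Here $\xi$ is the differential of a unitary character of a double cover of its stabilizer. The infinitesimal character of $\pi$ is $\xi$ plus a half sum of positive roots of the centralizer.

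**(HO2)** Consider the parameters $\xi$ of such quantizations in $\operatorname{supp}L^2(X)$ that have a fixed real centralizer $\mathfrak l_0$. Every element of their asymptotic cone with centralizer $\mathfrak l_0$ lies in the closure of $iG\cdot\mathfrak h_0^\perp$.

**Proof of (a)⇒(c).** Take $\Lambda_n$ from Proposition 5.1, and $\pi_n\in\operatorname{Disc}(X)$ with infinitesimal character $[\Lambda_n]$. Along a subsequence, $[\Lambda_n/n]\to[\lambda_\infty]$, where $\lambda_\infty\in V$ lies in no member of $\mathcal V$.

The family $\mathcal V$ contains $V\cap\alpha^\perp$ for every root $\alpha$ outside $\mathfrak l$. So (HO1) applies to $\pi_n$ for large $n$ and gives elements $\xi_n$. There are finitely many $G$-classes of real Levi subalgebras. After conjugating and passing to a subsequence, the $\xi_n$ have the same centralizer and $\xi_n/n\to\xi_\infty$.

The element $\xi_\infty$ is $\mathbf G$-conjugate to $\lambda_\infty$, so its centralizer is the same as that of the $\xi_n$. By (HO2),
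$$\xi_\infty\in\overline{iG\cdot\mathfrak h_0^\perp}.$$

By (6.1), an open dense subset of $i\mathfrak h_0^\perp$ consists of elements conjugate into $V_{\mathbb C}$. The map $\mathfrak g^*\to\mathfrak t/W$ is continuous. So there is a non-empty open set of $\xi\in i\mathfrak h_0^\perp$, each conjugate to some $\lambda\in wV_{\mathbb C}$ as close to $\lambda_\infty$ as we wish.

If $\lambda$ is close enough, then $\lambda_\infty\in wV$. By the definition of $\mathcal V$, this forces $wV=V$. Since $\xi\in i\mathfrak g_0^*$, we have $\bar\lambda=\theta\lambda$ for some $\theta\in\Theta$. Again by closeness, $\theta\lambda_\infty=\lambda_\infty$. By the definition of $\mathcal V$, $\theta$ is the identity on $V$.

Thus $\lambda$ is real, which means that $i\xi\in\mathfrak h_0^\perp$ is elliptic. This proves (c). ∎

Together with (c)⇒(b) from [HO, Thm. 1.7], this proves Theorem A for reductive $\mathbf H$.

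**Proof of Theorem B.** Start the construction from any discrete eigenvalue $[\Lambda_0]$. Take a maximal $\mathbb R$-torus in the centralizer of $\xi_n$, with Galois involution $\sigma$. Since $\Lambda_n$ is real and $\xi_n\in i\mathfrak g_0^*$, the element $\xi_n$ vanishes on the split part of this torus.

On the compact part, $2\xi_n$ agrees with an algebraic character $\gamma$ of the torus. Hence $4\xi_n=\gamma-\sigma\gamma$. It follows that $4\Lambda_n\in\mathcal L$, and so $4\Lambda_0\in\mathcal L$.

The unitary representations containing a given $K$-type have infinitesimal characters with bounded real part. This gives the second assertion. ∎

## 7. Real spherical spaces

The remaining case of Theorem A follows from the reductive case and the next proposition.

**Proposition 7.1.** *If a unimodular real spherical space $X$ has a discrete series, then $\mathbf H$ is reductive.*

*Proof.* We may again assume that $G$, $H$ and $\mathbf H$ are connected. Let $P=MAN$ be a minimal parabolic subgroup with $PH$ open. Put $\mathfrak a=\operatorname{Lie}A$ and $\mathfrak a_X=\mathfrak a/(\mathfrak a\cap\mathfrak h_0)$.

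Let $S\subset\mathfrak a_X^*$ be the set of spherical roots. Each is a non-negative combination of the roots of $N$. Put
$$\mathfrak a_X^-=\{Y:\ \sigma(Y)\le0\text{ for all }\sigma\in S\}.$$
We use three facts.

- The set $S$ is a system of simple roots, for the inner product induced by an invariant form [KK].
- There are a compact set $\Omega\subset G$ and finitely many points $x_j$ in open $P$-orbits with $X=\bigcup_j\Omega\exp(\mathfrak a_X^-)x_j$ [KKSS].
- The preimage of $S^\perp$ in $\mathfrak a$ normalizes $\mathfrak h_0$ [DKKS, §2].

First, $S^\perp=0$. Otherwise a one-parameter group acts properly on $X$ from the right. Its normalized action on $L^2(X)$ is unitary and commutes with $G$. The multiplicity space of a discrete series is finite-dimensional [KO], so this action has an eigenvector. That is impossible, because the matrix coefficients of a proper action vanish at infinity.

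Next, $\mathbf X$ is quasi-affine. By unimodularity, $\mathbf H$ fixes a non-zero vector in $\bigwedge^{\rm top}\mathfrak h\subset\bigwedge\mathfrak g$. The stabilizer $\mathbf H'$ of this vector normalizes $\mathbf H$. So $\mathbf X\to\mathbf G/\mathbf H'$ is an affine morphism onto a quasi-affine variety.

Embed $\mathbf X$ as the dense open orbit of an affine $\mathbf G$-variety over $\mathbb R$, and suppose that the boundary is non-empty. Its ideal contains a non-zero $P$-semi-invariant function $q$ [KK, §3]. The weight $\gamma\in\mathfrak a_X^*$ of $q$ is dominant, so $\langle\gamma,\sigma\rangle\ge0$ for all $\sigma\in S$.

Since $S$ is a basis with pairwise non-positive inner products, $\gamma$ is a non-negative combination of $S$. Therefore
$$|q(\exp(Y)x_j)|=e^{-\gamma(Y)}|q(x_j)|\ge|q(x_j)|>0\qquad(Y\in\mathfrak a_X^-).$$
Let $q_1,\dots,q_m$ be a basis of the $G$-module generated by $q$. By the polar decomposition, $\sum|q_i|^2$ is bounded away from zero on $X$.

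On the other hand, Kempf's theorem [Ke, Cor. 4.3] gives a real one-parameter subgroup that carries the base point to the boundary, where all $q_i$ vanish. This is a contradiction. So $\mathbf X$ is affine, and $\mathbf H$ is reductive by Matsushima's criterion. ∎

## References

- [BB] P. Belkale, P. Brosnan, *Periods and Igusa local zeta functions*, Int. Math. Res. Not. (2003); arXiv:math/0302090.
- [BG] J. Bernstein, S. Gelfand, *Tensor products of finite and infinite dimensional representations of semisimple Lie algebras*, Compositio Math. 41 (1980).
- [BK] Y. Benoist, T. Kobayashi, *Tempered homogeneous spaces IV*, J. Inst. Math. Jussieu 22 (2023).
- [BLZZ] R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, *Isolation of the cuspidal spectrum, with applications to the Gan–Gross–Prasad conjecture*, Ann. of Math. 194 (2021).
- [BS] E. P. van den Ban, H. Schlichtkrull, *The Plancherel decomposition for a reductive symmetric space II. Representation theory*, Invent. Math. 161 (2005).
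- [De] P. Delorme, *Formule de Plancherel pour les espaces symétriques réductifs*, Ann. of Math. 147 (1998).
- [DKKS] P. Delorme, F. Knop, B. Krötz, H. Schlichtkrull, *Plancherel theory for real spherical spaces: construction of the Bernstein morphisms*, J. Amer. Math. Soc. 34 (2021).
- [Dl] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163 (1970).
- [FJ] M. Flensted-Jensen, *Discrete series for semisimple symmetric spaces*, Ann. of Math. 111 (1980).
- [HC] Harish-Chandra, *Discrete series for semisimple Lie groups II*, Acta Math. 116 (1966).
- [HO] B. Harris, Y. Oshima, *On the asymptotic support of Plancherel measures for homogeneous spaces*, Duke Math. J. 173 (2024). Numbering follows arXiv:2201.11293.
- [Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).
- [Ki] F. Kirwan, *Cohomology of quotients in symplectic and algebraic geometry*, Princeton, 1984.
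- [KK] F. Knop, B. Krötz, *Reductive group actions*, arXiv:1604.01005.
- [KKOS1] B. Krötz, J. Kuit, E. Opdam, H. Schlichtkrull, *The infinitesimal characters of discrete series for real spherical spaces*, Geom. Funct. Anal. 30 (2020).
- [KKOS2] B. Krötz, J. Kuit, E. Opdam, H. Schlichtkrull, *Ellipticity and discrete series*, J. reine angew. Math. 782 (2022).
- [KKSS] F. Knop, B. Krötz, E. Sayag, H. Schlichtkrull, *Simple compactifications and polar decomposition of homogeneous real spherical spaces*, Selecta Math. 21 (2015).
- [Kn] F. Knop, *The asymptotic behavior of invariant collective motion*, Invent. Math. 116 (1994).
- [Ko] T. Kobayashi, *Conjectures on reductive homogeneous spaces*, arXiv:2204.08854.
- [KO] T. Kobayashi, T. Oshima, *Finite multiplicity theorems for induction and restriction*, Adv. Math. 248 (2013).
- [Ku] S. Kumar, *Proof of the Parthasarathy–Ranga Rao–Varadarajan conjecture*, Invent. Math. 93 (1988).
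- [MN] K. McGerty, T. Nevins, *Compatibility of t-structures for quantum symplectic resolutions*, Duke Math. J. 165 (2016).
- [MO] K. Maeda, Y. Oshima, *Square integrability of regular representations on reductive homogeneous spaces*, arXiv:2601.02188.
- [OM] T. Oshima, T. Matsuki, *A description of discrete series for semisimple symmetric spaces*, Adv. Stud. Pure Math. 4 (1984).
- [PV] P.-E. Paradan, M. Vergne, *Equivariant Dirac operators and differentiable geometric invariant theory*, Acta Math. 218 (2017).
- [Vo] D. Vogan, *The algebraic structure of the representations of semisimple Lie groups I*, Ann. of Math. 109 (1979).
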